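# Irie's density theorem without Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof that a $C^\infty$-generic Reeb flow on a closed three-manifold has dense periodic orbits. It uses no Floer homology, no spectral invariants and no Weyl law. Borsuk's antipodal theorem, applied to the Seiberg–Witten equations on a symplectic cap, produces a holomorphic cycle of action $O(\sqrt k)$ through any $k$ points of a long neck. If the closing lemma failed, each point would cost a fixed amount of action.

## 1. Introduction

We prove the following results of Irie [I1].

**Theorem 1.**
(a) *Let $(Y,\lambda)$ be a closed contact three-manifold. The set of $f\in C^\infty(Y,\mathbb R_{>0})$ for which the periodic Reeb orbits of $f\lambda$ have dense union is residual in the $C^\infty$ topology.*

(b) *Let $(\Sigma,g)$ be a closed Riemannian surface. The set of $f\in C^\infty(\Sigma,\mathbb R_{>0})$ for which the nonconstant closed geodesics of $f^2g$ have dense union is residual in the $C^\infty$ topology.*

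Both parts follow by a Baire argument (§6) from the strong closing lemma.

**Theorem 2.** *Let $(Y,\lambda)$ be a closed contact three-manifold, and let $h\ge0$ be smooth and not identically zero. For some $\tau\in[0,1]$, the form $\lambda_\tau=e^{\tau h}\lambda$ has a periodic Reeb orbit meeting $\{h>0\}$.*

**Previous proofs.** Irie's argument is a short deduction from the Weyl law for embedded contact homology (ECH), due to Cristofaro-Gardiner, Hutchings and Ramos [CGHR]. The simplest proof I know in the literature is that of Hutchings [H1, H2], whose spectral invariants are defined using holomorphic curves alone. For general $Y$, however, their finiteness and sublinear growth are proved by comparison with ECH [H1, §6].

Both proofs therefore rest on monopole Floer homology [KM2], Taubes's spectral flow estimates [T2], the construction of ECH and its cobordism maps, the isomorphism between the two theories [T3], and the Weyl law. Floer-free proofs are known in special cases, such as star-shaped hypersurfaces in $\mathbb R^4$. See the surveys [H2, I2].

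**What is new.** The proof below treats every $(Y,\lambda)$ and uses none of that theory. It uses the Seiberg–Witten equations, but no invariants, moduli spaces or gluing. It has two new steps.

1. On a cap with two concave ends and only one $L^2$ harmonic 2-form, Borsuk's theorem directly gives solutions satisfying $k$ constraints, with normalized energy $O(\sqrt k)$ (§§3–5).
2. Stokes' theorem, applied to a single holomorphic cycle in a neck with $k$ teeth, replaces spectral invariants and the action spectrum (§2).

Apart from textbook material on linear elliptic operators, Sard's theorem and integral currents, we quote four results, each stated where it is used:

- **(A)** the Giroux–Gay cap;
- **(B)** the linear theory of Atiyah, Patodi and Singer;
- **(C)** Borsuk's theorem;
- **(D)** a compactness theorem for Jacobians, due to Parise, Pigati and Stern.

We do not assume that $\lambda$ has any periodic orbit. The case $h=1$ thus reproves the three-dimensional Weinstein conjecture [T2]. We do not recover the Weyl law itself.

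**Borrowed ideas.** The perturbation $r\omega$ and the estimates for the two spinor components come from Taubes [T1]. Our existence step is a soft version of wall-crossing [KM1, LL], in the spirit of Furuta [Fu]. The boundary condition is a variant of a spectral section [MP]. Closing lemmas are derived from curves through many points in [EH, H1, Ed, CT]. Chen [Ch] obtained Reeb orbits from Taubes's curves in closed manifolds. Slowly varying necks appear in [FH, Pr]. Shibata [Sh] uses Seiberg–Witten solutions as Abelian Higgs configurations of controlled energy.

## 2. From holomorphic cycles to periodic orbits

We may assume that $Y$ is connected and $0\le h\le1$. Fix a complex structure $I$ on $\xi=\ker\lambda$ compatible with $d\lambda$. Let $g_\tau$ be the metric on $Y$ that equals $d\lambda_\tau(\cdot,I\cdot)$ on $\xi$ and makes the Reeb field of $\lambda_\tau$ a unit normal to $\xi$.

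A *profile* is a smooth function $\tau:(-\infty,0]\to[0,1]$, compactly supported in $(-\infty,-1)$, whose first four derivatives are bounded by $1/2$ in absolute value. On the *neck* $(-\infty,0)\times Y$, with first coordinate $s$, put
$$\Lambda=\lambda_{\tau(s)},\qquad \kappa=1+\tau'h,\qquad \hat\omega=\kappa\,ds\wedge\Lambda+d_Y\Lambda,\qquad g=\kappa^2ds^2+g_{\tau(s)}. \tag{1}$$
This is an almost Hermitian structure, in which $I$ sends $\partial_s/\kappa$ to the Reeb field of $\lambda_{\tau(s)}$. Note that $e^s\hat\omega=d(e^s\Lambda)$.

A *holomorphic cycle* is a locally integral 2-current $\Gamma$ in the neck, with $\partial\Gamma=0$, whose oriented tangent planes are almost everywhere complex lines. Write $\|\Gamma\|$ for its area measure. Sections 3–5 prove the following.

**Proposition 3.** *There are constants $C_*,c_*,\rho_*>0$ with this property. For every profile, every $0<\rho\le\rho_*$, every $k\ge1$ and all $p_1,\dots,p_k\in(-\infty,-1)\times Y$, some holomorphic cycle $\Gamma$ satisfies*
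$$\|\Gamma\|\big((-1,0)\times Y\big)\le C_*\sqrt k$$
*and has area at least $c_*\rho^2$ in the closed $\rho$-ball about each $p_l$.*

Suppose that Theorem 2 fails for $h$. We use this assumption only through the next lemma, in which $\mathbf M_\tau$ denotes mass with respect to $g_\tau$.

**Lemma 4.** *For all $L,\eta>0$ there is $N\ge1$ such that, for every $\tau\in[0,1]$ and every integral 1-cycle $Z$ in $Y$ with $Z(\lambda_\tau)\le L$,*
$$Z(h\lambda_\tau)\le\eta+N\big(\mathbf M_\tau(Z)-Z(\lambda_\tau)\big).$$

*Proof.* Otherwise take counterexamples $(\tau_N,Z_N)$, and let $\mathcal D_N\ge0$ be the quantity in parentheses. Then
$$\eta+N\mathcal D_N<\mathbf M_{\tau_N}(Z_N)\le L+\mathcal D_N.$$
So $\mathcal D_N\to0$ and the masses are bounded. The compactness theorem [Fe, 4.2.17] gives a limit $(\tau,Z)$ with $\mathbf M_\tau(Z)\le Z(\lambda_\tau)$ and $Z(h\lambda_\tau)\ge\eta$.

The integral cycle $Z$ is a sum of closed Lipschitz curves whose lengths add up to its mass [Fe, 4.2.25]. A unit vector $v$ has $\lambda_\tau(v)\le1$, with equality only for the Reeb vector. Hence all these curves are periodic Reeb orbits. One of them meets $\{h>0\}$, a contradiction. ∎

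*Proof of Theorem 2.* Let $\Gamma$ be a holomorphic cycle for some profile. For almost every $s$, its slice $\Gamma_s$ is an integral 1-cycle in $Y$ [Fe, 4.3]. Put
$$\mathcal A(s)=\Gamma_s(\Lambda),\qquad \mathcal A_h(s)=\Gamma_s(h\Lambda),\qquad \mathcal D(s)=\mathbf M_{\tau(s)}(\Gamma_s)-\mathcal A(s).$$

Each tangent plane of $\Gamma$ has an oriented orthonormal basis $(-Iv,v)$ with $v\in TY$ and $\Lambda(v)=\cos\vartheta\ge0$. On this plane,
$$ds\wedge\Lambda=\kappa^{-1}\cos^2\vartheta,\qquad d_Y\Lambda=\sin^2\vartheta,\qquad |ds|=\kappa^{-1}\cos\vartheta.$$
The slice is oriented by $v$, so $0\le\mathcal A_h\le\mathcal A$. Applying $\partial\Gamma=0$ to forms $\varphi(s)\Lambda$ gives, as distributions,
$$\mathcal A'=s_*\Big[\big(\kappa^{-1}\tau'h\cos^2\vartheta+\sin^2\vartheta\big)\|\Gamma\|\Big]\ \ge\ \tau'\mathcal A_h+\mathcal D. \tag{2}$$
The inequality follows from the coarea formula and $\sin^2\vartheta\ge(1-\cos\vartheta)\kappa^{-1}\cos\vartheta$, which holds because $\kappa\ge1/2$. In particular $\mathcal A$ has locally bounded variation. We take it right-continuous.

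We now choose the profile. Fix a smooth nondecreasing *ascent* $\sigma:[0,\ell]\to[0,1]$ that equals $0$ near $0$, equals $1$ near $\ell$, and obeys the derivative bounds. In $(0,\ell)\times Y$ fix a closed ball of radius $\rho\le\rho_*$ on which $\sigma'h/(1+\sigma'h)\ge c_1>0$. Choose, in this order,
$$\eta=\tfrac12c_1c_*\rho^2,\qquad k>(C_*/\eta)^2,\qquad L=e^{2k}C_*\sqrt k,$$
and then $N$ from Lemma 4.

Let the profile consist of $k$ teeth. Each tooth is a translate of the ascent, followed by a translate of the slow descent $\sigma(\ell-s/N)$, $0\le s\le N\ell$. Apply Proposition 3 to the $k$ translates of the ball.

By (2), $\mathcal A$ is nondecreasing on $(-1,0)$, so $\mathcal A(-1)\le C_*\sqrt k$. Also $\mathcal A'\ge-|\tau'|\mathcal A$ and $\int|\tau'|=2k$. Hence $\mathcal A\le L$ on $(-\infty,-1]$.

On an ascent, the density in (2) is nonnegative, and it is at least $c_1$ on the ball. So $\mathcal A$ gains at least $2\eta$.

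On a descent $|\tau'|\le1/N$, so (2) and Lemma 4 give
$$\mathcal A'\ge-|\tau'|(\eta+N\mathcal D)+\mathcal D\ge-\eta|\tau'|.$$
So $\mathcal A$ loses at most $\eta$.

Summing over the teeth gives $k\eta\le\mathcal A(-1)\le C_*\sqrt k$, contrary to the choice of $k$. ∎

## 3. A cap with one harmonic form

By Giroux [Gi], $\xi$ is supported by an open book. After positive stabilization its binding is connected. Gay's handle attachment along the binding [Ga, Proposition 2.11] then gives:

**(A)** *There is a compact symplectic four-manifold $(X,\omega)$, diffeomorphic to $[0,1]\times Y$ with one 2-handle attached, whose boundary $M=Y\sqcup Y'$ is concave and whose induced contact structure on $Y$ is $\xi$.*

Concave means that a Liouville field defined near the boundary points inward. After adding a piece of the symplectization and multiplying $\omega$ by a nonzero constant, we may assume that the induced contact form on $Y$ is $\lambda$.

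Let $\hat X=X\cup((-\infty,0]\times M)$. Given a profile, use (1) on the $Y$ end. On the $Y'$ end use the same formulas with its contact form and $\tau=0$. Extend $\omega$ by $e^s\hat\omega$. Extend the almost Hermitian structure over $X$, independently of the profile, so that
$$\omega=m\hat\omega,\qquad m>0,\qquad m=e^s\ \text{ on the ends}.$$
Then $\omega$ is closed, self-dual and square integrable, and $|\hat\omega|^2=2$. The metric is a product for $s\ll0$.

**Constants.** From now on, $C$ and $c$ are positive constants depending only on $(Y,\lambda,h)$ and on fixed choices such as $X$. They do not depend on the profile, on $k$, $\rho$ or the points, or on the parameters $n,T$ below. The derivative bounds on profiles give uniformly bounded geometry. With $\Delta=d^*d$, they also give
$$|\nabla\hat\omega|\le C,\qquad |dm|+|\Delta m|\le Cm,\qquad \int_{\hat X}m\le C.$$

**(B1)** [APS, I, Proposition 4.9] *On a manifold with cylindrical ends, taking cohomology classes identifies the $L^2$ harmonic forms with the image of $H^*_c\to H^*$.*

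In degree two, the dimension of this image is the rank of the intersection form. The radical of that form is the image of $H_2(M;\mathbb R)$ in $H_2(X;\mathbb R)$. As there is only one handle, the image of $H_2(Y;\mathbb R)$ already has codimension at most one. Since $\omega\neq0$ is harmonic, the rank is exactly one. Thus:

- the $L^2$ harmonic 2-forms on $\hat X$ are the multiples of $\omega$;
- $H_2(Y;\mathbb R)$ and $H_2(M;\mathbb R)$ have the same image in $H_2(X;\mathbb R)$.

A spin structure on $Y$ extends to a spin$^c$ structure $\mathfrak s_0$ on $X$, because $H^3(X,Y;\mathbb Z)=0$. By the second point, $c_1(\mathfrak s_0)|_M$ is torsion. Fix a connection on $\det\mathfrak s_0$ that on the ends is pulled back from a flat connection on $M$.

Next choose an integral class in $H^2_c(\operatorname{int}X)$ whose image in $H^2(X;\mathbb R)$ is a positive multiple of $[\omega]$. Represent it by a Hermitian line bundle $\mathcal L$ with a connection that is trivial on the ends.

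We obtain connections $A_n$ on $\mathfrak s_n=\mathfrak s_0\otimes\mathcal L^n$. For a spin$^c$ connection $A$, let $F_A$ be $i/2$ times the curvature of its determinant connection. This is a real form, and $F_{A-ia}=F_A+da$. The forms $F_n=F_{A_n}$ are supported in $X$, and for all sufficiently large $n$,
$$cn\le\int F_n\wedge\omega\le Cn,\qquad \int F_n\wedge F_n\ge cn^2. \tag{3}$$

## 4. Solving the Seiberg–Witten equations

Let $X_T=X\cup([-T,0]\times M)$ and $t=s+T$, and identify $M$ with $\{t=0\}$. Sets such as $\{t\ge\delta\}$ are understood to include $X$. We always take $T$ large, depending on $n$ and the profile. In particular the metric is a product on $\{t\le T/2\}$.

Fix $\delta\in(0,1/4)$, to be specified in the proof of Lemma 5. Fix a smooth cutoff $0\le\chi(t)\le1$ that equals $0$ on $\{t\le\delta\}$ and $1$ on $\{t\ge2\delta\}$.

Let $S^\pm$ be the spinor bundles of $\mathfrak s_n$, with Clifford multiplication $\operatorname{cl}$. On $S^+$, the operator $i\operatorname{cl}(\hat\omega)$ has eigenvalues $\pm2$. Write $\psi=\alpha+\beta$ accordingly, with $\alpha$ in the $+2$ eigenbundle $E$. Define the real self-dual form $q(\psi)$ by
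$$i\operatorname{cl}(q(\psi))=\psi\psi^*-\tfrac12|\psi|^2.$$
All inner products below are real. The Weitzenböck formula reads
$$D_A^*D_A=\nabla^*\nabla+\tfrac14\mathrm{scal}-i\operatorname{cl}(F_A^+).$$

### 4.1 Eliminating the connection

Let $\mathcal B$ be the $L^2$ closure of $d\Omega^1_c(\hat X)$. By Stokes' theorem, $\|b\|^2=2\|b^+\|^2$ for $b\in\mathcal B$. So $b\mapsto b^+$ is injective with closed range. The orthogonal complement of its range consists of the closed self-dual $L^2$ forms, and is therefore $\mathbb R\omega$.

Hence each $\psi$ in the Sobolev space $H^3(X_T;S^+)$ determines a unique number $r=r(\psi)$ and a unique form $F=F(\psi)\in F_n+\mathcal B$ such that
$$F^+=\tfrac r4\,\omega-\chi\,q(\psi)\quad\text{on }\hat X. \tag{4}$$
Note that $r$ is not prescribed: it is a function of $\psi$. Since $F-F_n\in\mathcal B$,
$$\int F\wedge\omega=\int F_n\wedge\omega,\qquad \int F\wedge F=\int F_n\wedge F_n. \tag{5}$$
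Let $F^\perp$ be the part of $F^+$ pointwise orthogonal to $\hat\omega$. Then (4) gives
$$f:=\langle F,\hat\omega\rangle=\tfrac12\big(rm-\chi|\alpha|^2+\chi|\beta|^2\big),\qquad |F^\perp|\le C\chi|\alpha||\beta|. \tag{6}$$

As $dF=0$, elliptic regularity gives $F\in H^3_{\rm loc}$, and $F$ is smooth near $M$. The form $F-F_n$ is exact on $X_{T+1}$, since its periods vanish. Take its $L^2$-minimal primitive $a_0$ there, which is coclosed. On $X_T$ put
$$a=a_0-d\big((1-\chi)\,\Delta_M^{-1}d_M^*(a_0|_M)\big),\qquad A=A_n-ia.$$
Then $F_A=F$, and $a|_M$ is coclosed. The map $\psi\mapsto a\in H^4(X_T)$ is even, continuous, and bounded on bounded sets.

Let $\theta=\theta(\psi)$ be the harmonic part of $a|_M$. Elliptic estimates on $M$ give
$$\sup_M\big|a|_M-\theta\big|\le C_1\sup_M|F|. \tag{7}$$

### 4.2 Estimates

Near $M$ write $D_A=\operatorname{cl}(dt)(\nabla_t+B_A)$, where $B_A$ is the Dirac operator of the slice. Call $\psi\in H^3$ a *solution* if, for $A=A(\psi)$ and $r=r(\psi)$,
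$$D_A\psi=0,\qquad \langle B_A\psi,\psi\rangle_{L^2(M)}\le-\|\psi\|^2_{L^2(M)},\qquad |r|\le T. \tag{8}$$
Solutions are smooth in the interior, by elliptic regularity.

**Lemma 5.** *There are constants $n_0$, $C_0\ge1$, $C$ and $K$, independent of the profile, such that for $n\ge n_0$ and $T$ large, every solution has the following properties.*

(a) *$|\psi|^2\le|r|m+C_0$ on $\{t\ge\delta\}$, and $\int_{0\le t\le1}(|\psi|^2+|\nabla\psi|^2)\le C$.*

(b) *$r>0$.*

(c) *With $R=rm+C_0$ and $W=R-|\alpha|^2$, we have $|\beta|^2\le W\le R$ on $\{t\ge2\delta\}$, and*
$$\int_{t\ge2\delta}mW\le Cn,\qquad \int_{t\ge2\delta}R(W+1)+\int_{X_T}|\nabla\psi|^2+\int_{\hat X}|F|^2\le CnT.$$

(d) *$\sup_M|F|<K$.*

*Proof.* The Weitzenböck formula and (4) give
$$\nabla^*\nabla\psi+\tfrac14\mathrm{scal}\,\psi+\tfrac12\chi|\psi|^2\psi-\tfrac12rm(\alpha-\beta)=0. \tag{9}$$
Pairing with $\psi$,
$$\tfrac12\Delta|\psi|^2+|\nabla\psi|^2+\tfrac12\chi|\psi|^4\le\tfrac12(|r|m+C)|\psi|^2. \tag{10}$$
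When (10) is integrated, the boundary term on the left is
$$\tfrac12\int_M\partial_t|\psi|^2=-\langle B_A\psi,\psi\rangle_{L^2(M)}\ge\|\psi\|^2_{L^2(M)}.$$
Note also that $|r|m\le Te^{-T/2}\le1$ on $\{t\le T/2\}$.

(a) Let $\varphi(t)$ be a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Integrating (10) against $\varphi^4$ gives
$$\|\psi\|^2_{L^2(M)}+\int\varphi^4\big(|\nabla\psi|^2+\tfrac12\chi|\psi|^4\big)\le C_2\int\varphi^2|\psi|^2,$$
with $C_2$ independent of $\delta$. By the fundamental theorem of calculus,
$$\int_{0\le t\le2\delta}|\psi|^2\le4\delta\Big(\|\psi\|^2_{L^2(M)}+\int_{0\le t\le2\delta}|\nabla\psi|^2\Big).$$
Fix $\delta$ with $8\delta C_2\le1$. Then this part of the right side is absorbed by the left. On $\{2\delta\le t\le2\}$ use $C_2\varphi^2|\psi|^2\le\frac12\varphi^4|\psi|^4+C$. We obtain bounds for $\|\psi\|_{L^2(M)}$ and $\int_{0\le t\le1}|\nabla\psi|^2$, and hence for $\int_{0\le t\le1}|\psi|^2$.

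Since $\Delta|\psi|^2\le C|\psi|^2$ on this collar, the mean value inequality bounds $|\psi|$ on $\{\delta\le t\le2\delta\}$. On $\{t\ge2\delta\}$, the function $v=|\psi|^2-|r|m$ satisfies
$$\Delta v\le|\psi|^2(C-v)+C|r|m.$$
At a positive interior maximum we have $\Delta v\ge0$ and $|r|m<|\psi|^2$, so $v\le2C$. This proves (a).

(b) By (3) and (5), $cn\le\int_{\hat X} mf\le Cn$. If $r\le0$, then (a) and (6) give $f\le C_0/2$ everywhere. As $\int m\le C$, this is impossible for $n\ge n_0$, once $n_0$ is large.

(c) The pointwise bounds follow from (a). By (6), $2f+C_0$ is nonnegative on $\hat X$, and it equals $W+|\beta|^2$ on $\{t\ge2\delta\}$. Hence $\int mW\le Cn$. Since $\int_{X_T}R\le CT$,
$$\int_{t\ge2\delta}R(W+1)\le T\int_{t\ge2\delta} mW+(C_0+1)\int_{X_T} R\le CnT.$$

On $\{t\ge2\delta\}$, both $|\psi|^2(rm+C-|\psi|^2)$ and $|F^+|^2$ are at most $CR(W+1)$. Integrating (10), and using (a) on the collar, bounds $\|\nabla\psi\|^2$ by $CnT$. The region $\{t\le2\delta\}$ contributes at most $C$ to $\|F^+\|^2$. So by (3) and (5),
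$$\|F\|^2=2\|F^+\|^2-\int F_n\wedge F_n\le CnT.$$

(d) Let $\mathcal E(t)=\int_{(-\infty,t]\times M}|F|^2$. On each slice $F$ is exact, and has a primitive $b$ with $\|b\|_{L^2(M)}\le C\|F\|_{L^2(M)}$. The number $\operatorname{cs}(t)=\int_{\{t\}\times M} b\wedge F$ does not depend on the primitive, and $|\operatorname{cs}(t)|\le C_3\mathcal E'(t)$.

In particular $\operatorname{cs}$ tends to zero along a sequence $t\to-\infty$. Stokes' theorem then gives $\int_{(-\infty,t]\times M}F\wedge F=\operatorname{cs}(t)$. By (a), $|F^+|\le C$ for $0\le t\le T/2$, and $F^+=r\omega/4$ for $t\le0$. Hence
$$\mathcal E(t)\le C(1+t)+C_3\mathcal E'(t)\qquad(0\le t\le T/2).$$
Multiply by $e^{-t/C_3}$ and integrate over $[1,T/2]$. By (c),
$$\mathcal E(1)\le C+Ce^{-T/(2C_3)}nT\le C+1$$
for $T$ large. On $\{|t|<\delta\}$ the form $F-\frac r4\omega$ is closed and anti-self-dual, hence harmonic. Interior estimates now bound $F$ on $M$ by a uniform constant. ∎

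### 4.3 The boundary condition

We need a Fredholm boundary condition that implies the inequality in (8) and lowers the index by only a bounded amount.

Let $\mathcal H$ be the space of harmonic 1-forms on $M$. For $\theta\in\mathcal H$, let $B_\theta$ be the Dirac operator on $M$ of $A_n-i\theta$. It does not depend on $n$, $T$ or the profile. Let $V=H^{5/2}(M;S^+)$, let $\Pi$ be the nonnegative spectral projection of $B_0$, and let $V_+=\Pi V$. We use the following facts [APS, BW].

**(B2)** *The operator $\psi\mapsto(D_{A_n}\psi,\Pi(\psi|_M))$, from $H^3(X_T;S^+)$ to $H^2(X_T;S^-)\oplus V_+$, is Fredholm and satisfies the usual elliptic estimates. Its complex index is $\frac1{8\pi^2}\int F_n\wedge F_n$ plus a term independent of $n$.*

**(B3)** *The spectral flow from a spin$^c$ Dirac operator on $M$ to its gauge transform by $w:M\to S^1$ is $\pm\frac12\langle[w]\smile c_1,[M]\rangle$.*

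By homotopy invariance, the index in (B2) does not depend on $T$ or the profile. By (3) it is at least $cn^2-C$. The spectral flow in (B3) vanishes here, because $c_1|_M$ is torsion.

Put $b_0=C_1K+1$. Fix a smooth $\zeta:\mathbb R\to[0,1]$ that vanishes exactly on $(-\infty,-b_0]$ and equals $1$ on $[0,\infty)$. The operators $\zeta(B_\theta)$ are norm-continuous in $\theta$. They are pseudodifferential with the same principal symbol as $\Pi$. So $\zeta(B_\theta)-\Pi$ has order $-1$, with bounds locally uniform in $\theta$.

**Lemma 6.** *There are an integer $N_0$ and an operator $Q:V\to V_+\oplus\mathbb C^{N_0}$, differing from $(\Pi,0)$ by a compact operator, that is injective on the range of $\zeta(B_\theta)$ for every $\theta\in\mathcal H$.*

*Proof.* Let $V_\theta(x)\subset V$ be the closed span of the eigenspinors of $B_\theta$ with eigenvalue greater than $x$. The map $\Pi:V_\theta(x)\to V_+$ is Fredholm. Its index is locally bounded in $(\theta,x)$. By (B3), it is periodic in $\theta$ under the lattice $2\pi H^1(M;\mathbb Z)$. We can therefore choose $N_0$ so that
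$$(\Pi,0):V_\theta(x)\to V_+\oplus\mathbb C^{N_0}$$
has real index less than $-\dim\mathcal H$, for all $\theta$ and all $x\in[-b_0-1,-b_0]$.

Cover $\mathcal H$ by countably many open sets, on each of which some such $x$ is never an eigenvalue. Over such a set the spaces $V_\theta(x)$ form a smooth bundle, and they contain the range of $\zeta(B_\theta)$. Let $Q$ range over the compact perturbations of $(\Pi,0)$. The map
$$(Q,\theta,v)\mapsto Qv,\qquad 0\ne v\in V_\theta(x),$$
is a submersion. For fixed $Q$ it is Fredholm of negative index. By the Sard–Smale theorem, it has no zeros for a residual set of $Q$. Intersect these countably many residual sets. ∎

The integer $N_0$ does not depend on $n$, $T$ or the profile.

Suppose that $Q\zeta(B_{\theta(\psi)})(\psi|_M)=0$. Then $\psi|_M$ involves only eigenvalues of $B_\theta$ that are at most $-b_0$. If also $\sup_M|F|\le K$, then (7) gives the boundary inequality in (8).

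### 4.4 Existence

**(C)** *Let $\Psi_0$ be a Fredholm operator of positive index between Hilbert spaces. Let $\Omega$ be a bounded, open, symmetric neighbourhood of $0$. If $\Psi$ is odd and continuous on $\overline\Omega$, and $\Psi-\Psi_0$ has relatively compact image, then $\Psi$ has a zero on $\partial\Omega$.*

This is Borsuk's theorem [De, §8]. Indeed, after a finite-rank change $\Psi_0$ is onto. Composing $\Psi$ with a right inverse of $\Psi_0$ gives an odd compact perturbation of the identity with values in a proper closed subspace. If it had no zero on $\partial\Omega$, its Leray–Schauder degree would be odd, and its image would contain a neighbourhood of $0$.

**Lemma 7.** *For each $k\ge1$ there is $n$ with $n_0\le n\le C\sqrt k$ such that the following holds for every profile and all large $T$. If $\Phi:H^3(X_T;S^+)\to\mathbb C^k$ is odd, continuous, and bounded on bounded sets, then some solution has $r=T$ and $\Phi(\psi)=0$.*

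*Proof.* Choose $n$ with $n_0\le n\le C\sqrt k$ so that the index in (B2) exceeds $N_0+k$. The map
$$\Psi(\psi)=\Big(D_{A(\psi)}\psi,\ \ Q\zeta(B_{\theta(\psi)})(\psi|_M),\ \ \Phi(\psi)\Big)$$
is odd and continuous. On bounded sets it is a compact perturbation of the operator $(D_{A_n}\psi,(\Pi(\psi|_M),0),0)$, which has positive index. For the first component, this holds because $\operatorname{cl}(a)\psi$ is bounded in $H^3$, which embeds compactly in $H^2$.

Consider the symmetric open set
$$\Omega_0=\{\psi:\ |r(\psi)|<T,\ \ \sup_M|F(\psi)|<K\}.$$
It contains $0$ for large $T$, because $r(0)$ does not depend on $T$ and Lemma 5(d) applies to $\psi=0$. By §4.3, every zero of $\Psi$ in $\overline{\Omega_0}$ is a solution.

For fixed $T$, these zeros are bounded in $H^3$. Indeed, Lemma 5 bounds $F^+$ in $L^\infty$ and $F$ in $L^2$. So $a$ is bounded in $W^{1,p}$ for every $p<\infty$, $\theta$ is bounded, and $\psi$ is bounded in $H^1$. Now
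$$D_{A_n}\psi=i\operatorname{cl}(a)\psi,\qquad \Pi(\psi|_M)=(\Pi-\zeta(B_\theta))(\psi|_M),$$
so the elliptic estimate bounds $\psi$ in $H^2$. Then (4) bounds $a$ in $W^{2,4}$, and a second application bounds $\psi$ in $H^3$.

Intersect $\Omega_0$ with an open ball about $0$ containing all these zeros, and apply (C). We get a zero on $\partial\Omega_0$. Lemma 5(d) excludes $\sup_M|F|=K$, and Lemma 5(b) excludes $r=-T$. So $r=T$. ∎

## 5. Proof of Proposition 3

Fix the profile, $\rho$ and the points $p_l$, and take $n$ from Lemma 7. We will let $r=T\to\infty$, and we work on compact subsets of the neck, where eventually $\chi=1$. Put
$$\varepsilon=(Tm+C_0)^{-1/2},\qquad u=\varepsilon\alpha.$$
Then $|d\log\varepsilon|\le C$. For a solution with $r=T$, we have $\varepsilon^{-2}=R$ and $|u|\le1$.

Give $E$ the connection obtained from $A$ by orthogonal projection, and write its curvature as $-iG$. Covariant derivatives of $u$ use this connection. The off-diagonal part of the connection on $S^+=E\oplus E^\perp$ is bounded by $C|\nabla\hat\omega|\le C$. The difference $G-F$ involves only this part and the Riemann curvature, so $|G-F|\le C$.

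Define
$$j=\langle\nabla u,iu\rangle,\qquad J=G+dj,\qquad e=|\nabla u|^2+\varepsilon^2|G|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}.$$
The *Jacobian* $J$ satisfies
$$J(v,w)=2\langle i\nabla_vu,\nabla_wu\rangle+(1-|u|^2)G(v,w),\qquad\text{so}\qquad |J|\le e. \tag{11}$$

**(D)** [PPS, Theorem 1.2(i)] *Fix a Hermitian line bundle over a closed oriented Riemannian manifold. Consider a sequence of smooth pairs $(u,\nabla)$ with $|u|\le1$, and constants $\varepsilon\to0$, for which $\int e$ is bounded. Then a subsequence of the Jacobians converges, as currents, to $2\pi$ times an integral cycle of codimension two.*

**Step 1: the constraints.** Let $U_l$ be the $\rho$-ball about $p_l$. For $\rho_*$ small, normal coordinates identify it with a Euclidean ball, with uniformly bounded distortion.

Let $P$ be the Poincaré homotopy operator of a ball, averaged over base points [IL, §4]. On forms of positive degree it satisfies $dP+Pd=\mathrm{id}$. Its kernel is $O(|x-y|^{-3})$. So $P$ is compact on $L^2$ and has norm at most $C\rho$ on $L^1$.

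Fix a unitary trivialization of $E$ over $U_l$, write $\nabla=d-ia_l$, and set
$$\Phi_l(\psi)=\int_{U_l}e^{-iPa_l}\,u\,dx.$$
Since $a_l$ is even in $\psi$ and $u$ is linear in $\psi$, Lemma 7 applies. For every large $T$, take a solution with $r=T$ and $\Phi_1=\dots=\Phi_k=0$.

**Step 2: the limit cycle.** We have
$$rm\,e\le Re\le C\big(|\nabla\psi|^2+|F|^2+R(W+1)\big).$$
So Lemma 5(c) gives $\int_{t\ge2\delta} me\le Cn$. Along a subsequence, $e\,d\mathrm{vol}$ converges on the neck to a measure $\mu$ with
$$\int m\,d\mu\le Cn\le C\sqrt k. \tag{12}$$

On a compact slab $[s_1,s_2]\times Y$, the function $\varepsilon$ is comparable to the constant $r^{-1/2}$. Identify $E$ there with a bundle pulled back from $Y$. Pull $(u,\nabla)$ back to $S^1\times Y$ by the folding map $S^1\to[s_1,s_2]$. Smooth the fold, keeping its slope bounded, on intervals so short (depending on $r$) that the energy stays bounded.

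Now (D) applies. Exhausting the neck by slabs and taking a diagonal subsequence, we get $J\to2\pi\Gamma$ for a locally integral cycle $\Gamma$ in the neck. By (11),
$$2\pi\|\Gamma\|\le\mu. \tag{13}$$
With (12), this gives the upper bound in Proposition 3.

**Step 3: the cycle is holomorphic.** Use (11) and $|G|^2=2|G^+|^2-*(G\wedge G)$, and complete the square:
$$e-\langle J,\hat\omega\rangle=2|\bar\partial u|^2+\varepsilon^2\Big(\langle G,\hat\omega\rangle-\frac{1-|u|^2}{2\varepsilon^2}\Big)^2+2\varepsilon^2|G^\perp|^2-\varepsilon^2*(G\wedge G).$$

By (6), the expression in large parentheses is $\frac12|\beta|^2+O(1)$, and $|G^\perp|\le C(|\alpha||\beta|+1)$. On sections of $E$, the operator $D_A$ is $\sqrt2\,\bar\partial$ up to a bounded term of order zero. So $D_A\alpha=-D_A\beta$ gives $|\bar\partial u|\le C\varepsilon|\nabla\beta|+C$. Therefore
$$e\le\langle J,\hat\omega\rangle-\varepsilon^2*(G\wedge G)+C\varepsilon^2\big(|\nabla\beta|^2+|\psi|^2|\beta|^2\big)+C. \tag{14}$$

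*The second term tends to zero as a distribution.* The closed forms $G'=r^{-1/2}G$ are bounded in $L^2_{\rm loc}$. They converge weakly to zero, because $G=J-dj$ with $J$ bounded in $L^1_{\rm loc}$ and $j$ bounded in $L^2_{\rm loc}$. On any coordinate ball, $G'=dPG'$, and $PG'\to0$ in $L^2$ because $P$ is compact. For a test function $\varphi$ on that ball,
$$\int\varphi\,\varepsilon^2\,G\wedge G=-\int d(\varphi\,r\varepsilon^2)\wedge PG'\wedge G'\longrightarrow0,$$
since $r\varepsilon^2$ is locally bounded in $C^1$.

*The third term has bounded density in the limit.* The bound on the off-diagonal part of the connection gives
$$|\langle\nabla\alpha,\nabla\beta\rangle|\le C(|\alpha||\nabla\beta|+|\nabla\alpha||\beta|),\qquad |\nabla\alpha|\le|\nabla\psi|+C|\psi|.$$
Hence
$$\langle\nabla\psi,\nabla\beta\rangle\ge\tfrac12|\nabla\beta|^2-C|\psi|^2-C|\nabla\psi||\beta|.$$
For a test function $\varphi$, pair (9) with $\varphi^2\beta/m$ and integrate. Dropping the nonnegative term containing $r$, we get
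$$\int\frac{\varphi^2}m\big(|\nabla\beta|^2+|\psi|^2|\beta|^2\big)\le C\int\frac{\varphi^2}m|\psi|^2+C_\varphi\|\nabla\psi\|_{L^2}\|\beta\|_{L^2(\operatorname{supp}\varphi)}.$$
By Lemma 5(c), the last term is $O(\sqrt r)$. Divide by $r$, and use $\varepsilon^2\le1/(rm)$ and $|\psi|^2\le rm+C_0$. This gives
$$\limsup\int\varphi^2\varepsilon^2\big(|\nabla\beta|^2+|\psi|^2|\beta|^2\big)\le C\int\varphi^2.$$

Let $\vec\Gamma$ be the oriented unit tangent plane of $\Gamma$. Passing to the limit in (14) and using (13),
$$2\pi\|\Gamma\|\le\mu\le2\pi\,\hat\omega(\vec\Gamma)\,\|\Gamma\|+C\,d\mathrm{vol}. \tag{15}$$
The measure $\|\Gamma\|$ is concentrated on a set of zero volume. So $\hat\omega(\vec\Gamma)\ge1$ holds $\|\Gamma\|$-almost everywhere. By Wirtinger's inequality, $\hat\omega(\vec\Gamma)=1$ and the tangent planes are complex lines.

**Step 4: the cycle has area in each ball.** On $U=U_l$ put $v=e^{-iP(a_l+j)}u$. Since $d(a_l+j)=J$, we have $dP(a_l+j)=a_l+j-PJ$. Therefore
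$$|dv|=|\nabla u+i(PJ-j)u|\le2|\nabla u|+|PJ|.$$
The constraint $\Phi_l=0$ gives $|\int_Uv\,dx|\le\|Pj\|_{L^1}$. By the Poincaré inequality,
$$\|u\|_{L^1(U)}=\|v\|_{L^1(U)}\le C\big(\rho\|\nabla u\|_{L^1(U)}+\rho^2\|J\|_{L^1(U)}\big).$$
The energy bound forces $|u|\to1$ in $L^2(U)$. In the limit,
$$\rho^4\le C\big(\rho^3\mu(\overline U)^{1/2}+\rho^2\mu(\overline U)\big),$$
so $\mu(\overline U)\ge c\rho^2$. By (15), $2\pi\|\Gamma\|(\overline U)\ge c\rho^2-C\rho^4$. These constants are uniform, so a small enough $\rho_*$ gives the lower bound. This proves Proposition 3, and with it Theorem 2. ∎

## 6. Proof of Theorem 1

This is Irie's Baire argument. Call a periodic orbit *nondegenerate* if its linearized return map, an element of $SL_2(\mathbb R)$, has trace different from $2$. Such matrices are dense in $SL_2(\mathbb R)$.

For a nonempty open set $U$ in $Y$ (respectively $\Sigma$), let $\mathcal F_U$ be the set of $f$ for which a nondegenerate periodic orbit (respectively closed geodesic) meets $U$. It is open, by the implicit function theorem. It suffices to show that it is dense, since we can then intersect over a countable base of open sets.

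(a) Given $f$, apply Theorem 2 to $f\lambda$ and a $C^\infty$-small $h$ supported in $U$. We get a nearby form $\lambda'$ with a simple periodic orbit $\gamma$ meeting $U$.

Choose a small chart in which $\lambda'=dz+x\,dy$ and $\gamma$ is the $z$-axis. Multiply $\lambda'$ by $e^\phi$, where $\phi$ is supported in the chart and equals $b(z)p(x,y)$ near the axis. Here $b$ is a bump function of integral one and $p$ is a small quadratic form. The orbit $\gamma$ survives. Its linearized return map is multiplied by the time-one map of the Hamiltonian $\pm p$, which can be any element of $SL_2(\mathbb R)$ near the identity. So an arbitrarily small $p$ makes $\gamma$ nondegenerate.

(b) Let $\pi:Y\to\Sigma$ be the unit cotangent bundle of $g$, with Liouville form $\lambda$. The geodesic flow of $f^2g$ is the Reeb flow of $(f\circ\pi)\lambda$. Apply Theorem 2 to $h\circ\pi$, with $h$ small and supported in $U$. We get a nearby conformal metric with a prime closed geodesic $\gamma$ meeting $U$.

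This geodesic has finitely many self-intersections. Choose a short arc avoiding them, with Fermi coordinates $(z,y)$. Multiply lengths by $e^\phi$, where $\phi$ is supported near the arc and equals $-b(z)y^2/2$ for small $y$. Then $\gamma$ remains a unit-speed geodesic, and the Gauss curvature along it changes by $b$.

By variation of constants in the Jacobi equation, the three components of the first variation of the return map are the integrals of $b$ against $y_1^2$, $y_1y_2$ and $y_2^2$, where $y_1,y_2$ is a basis of normal Jacobi fields. These three functions are linearly independent on every interval. So the map from $b$ to the return map is a submersion to $SL_2(\mathbb R)$ at $b=0$, and an arbitrarily small $b$ makes $\gamma$ nondegenerate. ∎
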